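# Wave tails of finite rank and Hadamard's problem in Minkowski spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smooth potentials $u$ for which the equation $(\Box-u)\phi=0$, in Minkowski spacetime of even dimension $m\ge4$, has tails that can be removed by finitely many linear conditions on the Cauchy data, or on characteristic data. They are the rational potentials defined by locus configurations in ${\bf C}^{m+2}$. Huygens' principle holds exactly when the order of the configuration is at most $(m-4)/2$. No analyticity, symmetry or time independence is assumed. In particular, we prove the conjecture of Chalykh, Feigin and Veselov on equations with a terminating Hadamard series.

## 1. Introduction

After a short pulse has passed an observer, the field may drop to zero at once, or it may linger as a tail. Bombelli and Sonego [1] compared several ways of expressing the absence of tails for the equation
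$$g^{ab}\nabla_a\nabla_b\phi+H^a\nabla_a\phi+K\phi=0\tag{1.1}$$
in $m$ spacetime dimensions. They showed that Huygens' principle (HP) is equivalent to the tail-free property (TF) and, for $m>2$, to the characteristic propagation property (CPP). For $m=2$ they also found all the CPP equations, and identified the equations solved by progressing waves of finite order with those solvable by the Kundt–Newman method. They left open the meaning of higher order progressing waves in terms of tails, their counterpart for $m>2$, and the determination of the tail-free equations. The last question is Hadamard's problem [2].

We shall treat these questions when the metric is conformally flat and $H_a$ is closed. Factor transformations then reduce (1.1) locally to
$$L\phi:=(\Box-u)\phi=0\tag{1.2}$$
in Minkowski spacetime. Since HP always fails for odd $m$, we take $m=2p+2\ge4$.

For $m=4$, HP forces $u=0$ [3], but Stellmacher found nontrivial examples for $m\ge6$ [4]. The problem has been solved for potentials depending on one variable [5,6], and for homogeneous potentials depending on two [7]. Berest and Veselov showed that Calogero–Moser potentials provide examples in many variables [8].

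The most general result we know of is due to Chalykh, Feigin and Veselov [9]. They associated a Huygens equation, in sufficiently high dimension, with every *locus configuration* of hyperplanes. They proved the converse under two assumptions: that the sequence of Hadamard coefficients terminates, and that these coefficients are all rational functions. They conjectured that the second assumption is unnecessary.

We remove both assumptions, and weaken HP itself to the requirement that the tail have finite rank. The main task is to prove that $u$ is rational. The mechanism is visible for $m=4$, where the tail along a null line is $-(F(s)-F(s'))/(s-s')$, with $F'=u$. By a classical theorem of Kronecker, such a kernel has finite rank only if $F$ is rational. In higher dimensions the same idea controls only $\Box^{p-1}u$, and most of our work goes into the remaining part of $u$.

Section 2 expresses the tail in terms of formal plane waves. Section 3 contains the definitions and the theorem, which is proved in sections 4–8. Section 9 lists some consequences and open questions. The problem is local, and we take spacetime to be a causal diamond $\cal M$.

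## 2. The wave equation in null coordinates

We use coordinates $x=(s,y,v)$, where $y$ has $2p$ components, such that
$$\Box=\Delta_y-2\partial_s\partial_v,\qquad \Gamma:=(x-x')^2=(y-y')^2-2(s-s')(v-v').$$
Let $F_j(t)=\delta^{(p-1-j)}(t)$ for $j<p$, and $F_j(t)=t_+^{j-p}/(j-p)!$ for $j\ge p$. Then $F_j$ is homogeneous of degree $j-p$, and $F_j'=F_{j-1}$, $tF_j=(j-p+1)F_{j+1}$. For complex arguments we regard the $F_j$ as symbols obeying these rules.

Up to a constant factor, the retarded Green function has the expansion [2,10]
$$E=\sum_{j\ge0}A_j(x,x')\,F_j(-\Gamma/4),\qquad A_0=1.\tag{2.1}$$
One may take for $A_j$ the Hadamard coefficients $U_j$, the regular solutions of $(j+(x-x')\cdot\partial_x)U_j=LU_{j-1}$. The tail $V(x,x')$ is smooth up to the light cone, with expansion
$$V=\sum_{j\ge p}A_j\,{(-\Gamma/4)^{j-p}\over(j-p)!}.\tag{2.2}$$
In the rest of this section $u$ is holomorphic on a small domain in ${\bf C}^m$. The series (2.2) with $A_j=U_j$ then converges near the diagonal, and $LV=0$.

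Null directions are parametrised by $k=(1,\kappa,\kappa^2/2)$, with $\kappa\in{\bf C}^{2p}$. Put
$$D=\partial_s+\kappa\cdot\partial_y+\tfrac12\kappa^2\partial_v,\qquad \eta=y-s\kappa,\qquad\zeta=v-\kappa\cdot y+\tfrac12s\kappa^2 .$$
The variables $(\kappa,\eta,\zeta)$ label null lines. In the coordinates $(s,\kappa,\eta,\zeta)$ we have $D=\partial_s$ and $\Box=\Delta_\eta-2\partial_s\partial_\zeta$.

Write $h=1/\omega$. A *formal plane wave* is a series $W=1+\sum_{j\ge1}w_j(x,\kappa)h^j$ with $L(We^{\omega\zeta})=0$, that is,
$$2Dw_{j+1}=Lw_j,\qquad\hbox{and in particular}\qquad 2Dw_1=-u.\tag{2.3}$$
If $w_j$ is regarded as a function of the null vector $k$, homogeneous of degree $-j$, this notion is independent of the Lorentz frame.

Let $\Psi$ be the formal plane wave that equals $1$ on the plane $s=s'$. Define
$$\tau=s-s',\qquad\vartheta=-{\Gamma\over2\tau},\qquad{\cal G}=\exp\Bigl(-{h\over2\tau}\Delta_\kappa\Bigr),\qquad \sum_jB_jh^j={\cal G}\Psi.\tag{2.4}$$

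**Lemma 1.** *Let $E$ be any formal solution of (1.2) of the form (2.1), with the $A_j$ holomorphic near the diagonal. Then $E=(2/\tau)^p\sum B_jF_j(\vartheta)$, where $B_j$ is evaluated at $\kappa=(y-y')/\tau$. Hence $V$ does not depend on the choice of the $A_j$, and*
$$B_j=(\tau/2)^p\,\bigl[(-\partial_{v'})^{j-p}V\bigr](x,x-\tau k),\qquad j\ge p.\tag{2.5}$$

*Proof.* Expand the $A_j$ in $v'$ about the cone. This gives $E=(2/\tau)^p\sum C_jF_j(\vartheta)$, where the $C_j$ are independent of $v'$, $C_0=1$, and $C_j=O(\tau)$ at fixed $\kappa$ for $j\ge1$. Since $\vartheta$ has null gradient and $\Box\vartheta=-2p/\tau$, the equation $LE=0$ reads
$$2DC_{j+1}=\tau^pL(\tau^{-p}C_j).\tag{2.6}$$
These conditions determine the $C_j$, so it suffices to verify them for the $B_j$.

If $\Phi$ is polynomial in $\kappa$ and $\omega\tau<0$, then
$$\int e^{\omega(\zeta(x)-\zeta(x'))}\Phi\,d\kappa=(-2\pi/\omega\tau)^pe^{\omega\vartheta}\,({\cal G}\Phi)\big|_{\kappa=(y-y')/\tau}.$$
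Differentiation under the integral shows that $L$ acts on the right hand side by replacing $\Phi$ with $(L-2\omega D)\Phi$. At each order in $h$ this identity involves finitely many derivatives of $\Phi$, so it holds for all $\Phi$. Taking $\Phi=\Psi$ gives (2.6) for the $B_j$.

Let $\cal O$ be the ring of holomorphic functions of $(x,\tau,\tau\kappa,\tau\kappa^2)$. Then $L$ maps $1$ and $\tau\cal O$ into $\cal O$. Integration along null lines from $s=s'$ maps $\cal O$ into $\tau\cal O$, and $\Delta_\kappa/\tau$ preserves $\tau\cal O$. Thus $\Psi_j$ and $B_j$ belong to $\tau\cal O$ for $j\ge1$. ∎

A conformal transformation multiplies $\Gamma$ by a product $\lambda(x)\lambda(x')$, and acts on $u$ with weight $-2$. By Lemma 1 it multiplies $V$ by $\lambda(x)^p\lambda(x')^p$.

We next recover $\Psi$ from an arbitrary $W$, by the dressing method of soliton theory. (A related formula in one variable is used in [6].) Put $q=-\omega\kappa$, and compose series in $h$ as symbols of operators in $(y,v)$:
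$$a\circ b=\sum_{I,j}{1\over I!\,j!}\,(\partial_q^I\partial_\omega^ja)\,(\partial_y^I\partial_v^jb),\qquad \partial_q=-h\partial_\kappa,\quad\partial_\omega=-h(h\partial_h+\kappa\cdot\partial_\kappa).\tag{2.7}$$
This product is associative, and every series $1+O(h)$ has an inverse.

Let $\cal H$ be the symbol of $(2\partial_v)^{-1}(\Delta_y-u)$, and ${\cal H}_0$ its value for $u=0$. Then (2.3) becomes $\partial_sW={\cal H}\circ W-W\circ{\cal H}_0$. Consequently, the formal plane waves are exactly the products $W\circ\gamma$, where $\gamma$ is a *free* wave, i.e., one for $u=0$. In particular,
$$\Psi=W\circ\gamma_{s'},\tag{2.8}$$
where $\gamma_{s'}$ is the free wave equal to $W^{-1}$ on $s=s'$. By (2.3), each coefficient of $\gamma_{s'}$ is a polynomial in $\tau$ and in derivatives of the coefficients of $W^{-1}$ at $(x-\tau k,\kappa)$.

Suppose now that $V=\sum_{i=1}^ra_i(x)b_i(x')$. After substitution of (2.8) and multiplication by a power of $\tau$, each equation (2.5) becomes a finite *bilinear identity*
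$$\sum_\nu f_\nu(x,\kappa)\,g_\nu(x-\tau k,\kappa)=0.\tag{2.9}$$
Each $f_\nu$ is a polynomial in $(s,\kappa)$ times either an $a_i$ or a derivative of a coefficient of $W$. Each $g_\nu$ is a differential polynomial in the $w_j$ and $b_i$, with coefficients polynomial in the coordinates.

## 3. Definitions

Consider data supported in a compact subset $\cal C$ of a smooth achronal hypersurface, which need not be connected. At points in the chronological future of every point of $\cal C$, the resulting field is a constant multiple of
$$\int_{\cal C}dS'\,n^a\bigl(V\,\partial'_a\phi-\phi\,\partial'_aV\bigr).\tag{3.1}$$
We call this function the tail of the data.

> **TF$_r$:** For every spacelike $\cal C$, the tails of data supported in $\cal C$ span a space of dimension at most $r$.

> **CPP$_r$:** The same holds for every null $\cal C$.

> **R$_r$:** At every point $x$, the matrix of derivatives $(\partial_x^I\partial_{x'}^JV)(x,x)$ has rank at most $r$.

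Thus TF$_r$ says that $r$ linear conditions on the data suffice to remove the tail. A different weakening of HP, in which one of the two Cauchy data is set to zero, was studied in de Sitter spacetime by Yagdjian [11].

The two-dimensional case motivates these definitions, although we shall not use it in the proofs. There, null data $\varphi(s)$ produce a field $f\varphi+\int^s{\cal K}(\cdot\,;s')\varphi(s')ds'$. If $\cal K$ has finite rank and the coefficients are analytic, an ordinary differential operator $P^*$ in $s'$ annihilates $\cal K$. The data $\varphi=PR$ then produce a progressing wave with wave form $R$. Conversely, if the data $PR$ leave no tail for compactly supported $R$, then $P^*{\cal K}=0$, and $\cal K$ has finite rank. Finite rank is therefore a natural substitute for the progressing wave property when $m>2$.

To describe the potentials, equip ${\bf C}^{m+2}$, with coordinates $X=(x,X_+,X_-)$, with the quadratic form $(X,X)=x^2-2X_+X_-$. Put $X(x)=(x,1,x^2/2)$. This vector is null, $(X(x),X(x'))=-\Gamma/2$, and conformal transformations act through $O(m+2,{\bf C})$.

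Let $\cal A$ be a finite, possibly empty, set of pairwise non-proportional non-null vectors $\alpha$, with positive integer multiplicities $\mu_\alpha$. Put $c_\alpha=\mu_\alpha(\mu_\alpha+1)(\alpha,\alpha)$ and
$$u_{\cal A}(X)=\sum_{\alpha\in\cal A}{c_\alpha\over(\alpha,X)^2}.\tag{3.2}$$
Following [9], $\cal A$ is a *locus configuration* if, for each $\alpha\in\cal A$ and $l=1,\ldots,\mu_\alpha$,
$$R_{\alpha,l}(X):=\sum_{\beta\ne\alpha}{c_\beta\,(\alpha,\beta)^{2l-1}\over(\beta,X)^{2l+1}}=0\qquad\hbox{whenever }(\alpha,X)=0.\tag{3.3}$$

We need the following result ([9], theorem 3.1, and theorem 2.3 with its proof). For a locus configuration there are functions $\psi_j(X,Y)=\psi_j(Y,X)$, with $\psi_0=1$ and $\psi_j=0$ for $j>\sum\mu_\alpha$, such that
$$2\,Y\cdot\partial_X\psi_{j+1}=-(\Delta_X-u_{\cal A})\psi_j .\tag{3.4}$$
Each $\psi_j$ is homogeneous of degree $-j$ in $X$, and becomes a polynomial on multiplication by $\prod_\alpha[(\alpha,X)(\alpha,Y)]^{\mu_\alpha}$. The sum $\sum\psi_je^{(X,Y)}$ is the Baker–Akhiezer function. We call the largest $j$ with $\psi_j\ne0$ the *order* of $\cal A$.

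> **LC$_N$:** We have $u(x)=u_{\cal A}(X(x))$ for a locus configuration of order at most $N$.

**Theorem.** *Let $m=2p+2\ge4$, and let $u$ be smooth on $\cal M$.*

*(a) For each $r\ge0$, the properties TF$_r$, CPP$_r$ and R$_r$ are equivalent. For $r=0$ they are equivalent to HP.*

*(b) They hold for some $r$ iff LC$_N$ holds for some $N$.*

*(c) HP holds iff LC$_{p-1}$ holds. In that case $\cal A$ spans a space of dimension at most $p-1$, and a complex conformal transformation makes $u$ homogeneous of degree $-2$.*

The proof also gives (b) and (c) for holomorphic $u$, with finite rank meaning R$_r$ and HP meaning $V=0$.

## 4. Reduction to holomorphic potentials

We first show that TF$_r$ and CPP$_r$ each imply R$_r$. Near a point $o$, choose points $z_0,\ldots,z_r$ whose mutual separations are nearly parallel to a fixed spacelike hyperplane. Choose $x_0,\ldots,x_r$ in their common chronological future.

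Under TF$_r$, let the normal derivative of the data concentrate at each $z_j$ in turn. This gives
$$\det V(x_i,z_j)=0.\tag{4.1}$$

On a null hypersurface, integration by parts turns (3.1) into $-\int\phi\,(2n\cdot\partial'+\theta)V\,dS'$, where $\theta$ is the expansion ([1], section 5). Take for $\cal C$ a union of small pieces of light cones, one through each $z_j$. Then CPP$_r$ gives
$$\det\bigl[(2n_j\cdot\partial'+\theta_j)V(x_i,z_j)\bigr]=0 .$$
As in [1], we use the freedom in the expansion. Since $m>2$, moving the vertices along the generators varies the $\theta_j$ independently. The coefficient of $\theta_0\cdots\theta_r$ gives (4.1) again.

These configurations fill an open cone with apex $(o,\ldots,o)$, so the Taylor series of the determinant in (4.1) vanishes there. Its coefficients are, up to factorials, the minors of order $r+1$ of the matrix in R$_r$. Hence R$_r$ holds.

Sections 5 and 6 are devoted to the following statement.

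**Proposition 2.** *A holomorphic potential satisfying R$_r$ is rational.*

Let us deduce the same for smooth potentials. By (2.2), R$_r$ is a system of differential polynomial equations for $u$ with rational coefficients. In a differential field, being a ratio of polynomials of degree at most $d$ is expressed by the vanishing of finitely many generalised Wronskians of the elements $x^I$ and $x^Iu$, $|I|\le d$.

Seidenberg's embedding theorem [12] says that every finitely generated differential extension of ${\bf Q}(x)$ embeds, over ${\bf Q}(x)$, in a field of meromorphic functions. By Proposition 2, a solution of R$_r$ in any differential field therefore satisfies these Wronskian equations for some $d$. One value of $d$ works for all solutions, since otherwise an ultraproduct would give a solution for which no value works. Thus the Taylor series $\hat u_x$ of a smooth solution is rational, of degree at most $d$, at every point $x$.

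Let $\Lambda_x\ne0$ be the space of pairs $(P,Q)$ of polynomials of degree at most $d$ with $Q\hat u_x=P$. It is the kernel of the matrix of all derivatives at $x$ of the functions $x^I$ and $x^Iu$. On the open set where $\dim\Lambda_x$ is minimal, these kernels form a smooth bundle. The derivative of a section is again a section, so $\Lambda_x$ is locally constant there.

At a boundary point of a component of this set, the relations $Q\hat u=P$ persist by continuity. Hence $\hat u$ is the same rational function there, and $\Lambda_x$ is the same space. The component is therefore all of $\cal M$, and $u$ is a rational function without poles in $\cal M$.

From now until the end of section 7.1, $u$ is holomorphic and $V=\sum_{i=1}^ra_i(x)b_i(x')$. Both families $a_i$ and $b_i$ are linearly independent, and $r=0$ is allowed.

## 5. Plane waves that are rational in the direction

Let $K_0$ be the field generated over ${\bf C}(x)$ by $u$ and its derivatives. We use standard facts of differential Galois theory [13].

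**Proposition 3.** *There is a formal plane wave with all $w_j\in K_0(\kappa)$.*

*Proof.* Suppose that $w_1,\ldots,w_{j-1}\in K_0(\kappa)$ have been found, but that $Lw_{j-1}$ has no $D$-primitive in $K_0(\kappa)$. On a polydisc where they are holomorphic, complete them to a holomorphic formal plane wave $W$. Then $w_j$ is transcendental over $K_0(\kappa)$, and adjoining it introduces no new $D$-constants.

For a null line $\ell$, let $K_\ell$ be the field generated over ${\bf C}(s)$ by the restrictions to $\ell$ of all derivatives of $u$. We claim that $w_j|_\ell\notin K_\ell$ when $\ell$ avoids countably many proper analytic sets.

Indeed, consider any finite set of monomials in $s$ and the derivatives of $u$. Choose among them a basis $M_i$ of their span over the $D$-constants. The Wronskian of the $M_i$ and $w_jM_i$ is nonzero. We require that it not vanish identically on $\ell$, and that the coefficients expressing the other monomials in this basis be regular at $\ell$. There is then no relation $Qw_j=P$ on $\ell$ with $P$, $Q$ complex linear combinations of the monomials and $Q|_\ell\ne0$. This proves the claim. We also require that the denominators of $w_1,\ldots,w_{j-1}$ not vanish identically on $\ell$.

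Expand $W$ about such a line in the variables $(\kappa,\eta,\zeta)$. By (2.3), the Taylor coefficients satisfy finite triangular systems of linear differential equations over $K_\ell$. They therefore lie in an increasing union of Picard–Vessiot extensions. This union has a differential automorphism $\sigma$ over $K_\ell$ with $\sigma w_j|_\ell=w_j|_\ell+c$, where $c\ne0$ is a constant.

The series $\sigma W$ again solves (2.3). Hence $\sigma W=W\circ\gamma$ for a free wave
$$\gamma=1+\gamma_jh^j+\cdots,\qquad\gamma_j|_\ell=c.$$
The Taylor coefficients of a free wave are polynomials in $s$, so $\sigma$ fixes them. It follows that
$$(\sigma-1)^nW=W\circ(\gamma-1)^{\circ n}=\gamma_j^nh^{jn}+\cdots.\tag{5.1}$$

Extend $(\sigma-1)^n$ to a ${\bf C}(s)$-linear map $T_n$ defined also on the $a_i|_\ell$. Restrict the bilinear identities (2.9) to $\ell$, and apply $T_n$ to the first factors. By (2.8) and (5.1), the left hand side of (2.5) becomes zero at all orders below $jn$, and $c^n$ at order $jn$.

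For generic $s$, the vector $\lambda_i=(T_na_i)(s)$ therefore satisfies
$$\sum_i\lambda_i\,\partial_v^lb_i\big|_\ell=0$$
for $0\le l<jn-p$, but not for $l=jn-p$. The subspaces of ${\bf C}^r$ defined by the first so many of these equations form a decreasing sequence, which must stabilise. For large $n$ we have a contradiction. ∎

We fix such a $W$ from now on.

## 6. Rationality of the potential

We shall use the classical fact that a holomorphic function which is rational, or algebraic, in each variable separately is so jointly [14]. It applies to functions with that property along null lines, because null vectors span ${\bf C}^m$.

### 6.1. Two copies of the equation

Let $K$ be an algebraic closure of the differential field generated by $K_0$, the $a_i$ and the $b_i$. Let ${\bf A}\subset K$ be the field of algebraic functions of $x$. Any finitely many elements of $K$ can be realised as holomorphic functions on a small domain.

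*Every $J\in K(\kappa)$ with $DJ=0$ belongs to ${\bf C}(x,\kappa)$.* To see this, fix generic $x$ and $\kappa_0$. The function
$$J(x+tk(\kappa_0),\kappa)=J(x+tk(\kappa_0)-tk(\kappa),\kappa)$$
has Taylor coefficients at $\kappa_0$ that are polynomials in $t$. Being rational in $\kappa$, it belongs to ${\bf C}(t)(\kappa)$. The normalised coefficients of $J$ are thus rational along generic null lines, and hence rational.

Given an automorphism $\varepsilon$ of ${\bf A}$ over ${\bf C}(x)$, form $K\otimes_{\bf A}K$, twisting one factor by $\varepsilon$. This differential ring is a domain, because $\bf A$ is algebraically closed. Let $\Omega$ be the algebraic closure of its field of fractions. Denote by $\iota_1,\iota_2$ the two embeddings of $K(\kappa)$ in $\Omega(\kappa)$, and put
$$g=\iota_1W\circ(\iota_2W)^{-1}=1+\sum_{j\ge1}g_jh^j,\qquad f=g_1=\iota_1w_1-\iota_2w_1.\tag{6.1}$$
Then $2Df=\iota_2u-\iota_1u$. Our aim is to prove that $\iota_1u=\iota_2u$. For $\varepsilon={\rm id}$ this says that $u$ is algebraic, and for all $\varepsilon$ it then says that $u$ is rational.

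Expanding (2.9) in $\tau$ gives $\sum f_\nu D^ng_\nu=0$ for all $n$. By the Wronskian criterion, $\sum f_\nu\otimes g_\nu$ vanishes in the tensor product over the $D$-constants. We have just seen that $\iota_1$ and $\iota_2$ agree on these constants. Hence (2.9) remains true, as a series in $\tau$, when $\iota_1$ is applied to the first factors and $\iota_2$ to the second.

This operation turns (2.8) into $g\circ\iota_2\Psi$, while the right hand side of (2.5) remains $O(\tau^p)$. We conclude that
$$\hbox{for }j\ge p,\hbox{ the coefficient of }h^j\hbox{ in }{\cal G}(g\circ\iota_2\Psi)\hbox{ is }O(\tau).\tag{6.2}$$
Here $\iota_2\Psi=1+O(\tau)$, and its Taylor coefficients in $\tau$ are polynomial in $\kappa$. The same statement holds with $\iota_1$ and $\iota_2$ exchanged, and $g$ replaced by $g^{-1}$.

The coefficient of $h^p\tau^{1-p}$ in (6.2) gives
$$\Delta_\kappa^{p-1}f=0.\tag{6.3}$$
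For $p=1$ this proves Proposition 2. In the rest of its proof we take $p\ge2$.

### 6.2. The poles of $w_1$

**Lemma 4.** *Let $S$ be an irreducible component, over $K$, of the polar divisor of $w_1$ on the quadric of null directions. Then at least one of the following holds:*

*(i) $S$ and the principal part of $w_1$ along $S$ are defined over $\bf A$;*

*(ii) $S$ is a hyperplane section $k\cdot n(x)=0$, and the distribution $n^\perp$ is integrable.*

*Proof.* The argument is modelled on the use of Segre chains in [15]. Take generic coordinates, and write $\kappa=(\kappa_1,\hat\kappa)$. Near a generic point of $S$,
$$w_1=\sum_{j=1}^a{c_j(x,\hat\kappa)\over(\kappa_1-\theta(x,\hat\kappa))^j}+\hbox{holomorphic terms},$$
where $\theta$, the $c_j$ and all their derivatives are holomorphic, and algebraic in $\hat\kappa$.

Call a holomorphic map $t\mapsto x(t)$ into this neighbourhood, with any number of parameters, *tame* if it is algebraic and all derivatives of $\theta$ and the $c_j$ at $(x(t),\hat\kappa)$ are algebraic functions of $(t,\hat\kappa)$. Constant maps are tame.

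Given a tame map, fix $\hat\kappa_0$ and put $\kappa(t)=(\theta(x(t),\hat\kappa_0),\hat\kappa_0)$. We claim that
$$x(t,t')=x(t)+t'k(\kappa(t))\tag{6.4}$$
is tame for small $t'$.

By (2.3), $w_1(x+t'k(\kappa),\kappa)-w_1(x,\kappa)$ is holomorphic. Hence the Taylor coefficients of $\theta$ and $c_j$ at $(x(t,t'),\hat\kappa_0)$ are rational functions of $t'$, $\kappa(t)$ and those at $(x(t),\hat\kappa_0)$. They are therefore algebraic in $(t,t')$.

Now let a power series in $\hat\kappa$ have its coefficients in some field. If it is algebraic in $\hat\kappa$ over a larger field, it is so over the original one, because the coefficients of an algebraic relation are solutions of linear equations over that field. This proves the claim.

Choose a tame map of maximal rank, and restrict it so that its image is a submanifold $\cal N$. By (6.4), $T_x\cal N$ contains the directions in $S_x$. These form a null cone of dimension $m-2>m/2$, so they span at least a hyperplane.

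If $\cal N$ is open, $\theta$ and the $c_j$ are algebraic, which is (i). Otherwise the directions in $S_x$ span a hyperplane, and $\cal N$ is an integral hypersurface. We may choose the original neighbourhood so that the span has constant dimension and, if it is a non-integrable hyperplane field, so that $n\wedge dn$ vanishes nowhere. This gives (ii). ∎

### 6.3. The potential is algebraic

Take $\varepsilon={\rm id}$, and suppose that $f\ne0$. Since $f$ is homogeneous of degree $-1$ in $k$, it has a pole. The principal parts along components of type (i) cancel in (6.1). Every pole of $f$ is therefore the image under $\iota_1$ or $\iota_2$ of a component of type (ii). Choose the Lorentz frame so that $\partial_v$ is orthogonal to none of the corresponding vectors $n$.

On $k\cdot n=0$ we have $(\partial_\kappa(k\cdot n))^2=n^2$. The most singular term in (6.3) thus forces $n^2=0$. Each pole is consequently a cone
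$$z^2=0,\qquad z=\kappa-\bar\kappa(x),$$
with $n$ proportional to $k(\bar\kappa)$. Fix one such pole, of order $a\ge1$, and let $\nu$ denote the order of vanishing at its vertex $z=0$. We shall obtain two incompatible bounds on $\nu(f)$.

*First bound: $\nu(f)\le-2$.* Let $\chi\ne0$ be the restriction of $(z^2)^af$ to the cone. Applying $\Delta_\kappa$ to a pole of order $a$ with leading coefficient $\chi$ gives a pole of order at most $a+1$, with coefficient $-4a(z\cdot\partial_z+p-a-1)\chi$. Hence (6.3) implies
$$\prod_{i=0}^{p-2}\,(z\cdot\partial_z+p-a-1-i)\,\chi=0 .$$
So $\chi$ is a sum of homogeneous functions of degrees at most $a-1$.

Write $(z^2)^af=P/Q$, where $Q$ is a product of the quadrics defining the other poles. The lowest term of each such quadric at $z=0$ is constant or linear. Restriction to the cone therefore leaves the order of $Q$ unchanged, while it can only increase that of $P$. Thus $\nu(f)\le(a-1)-2a\le-2$.

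*Second bound: $\nu(f)>-2$.* Put $e_i=\partial_{y_i}+\bar\kappa_i\partial_v$, so that
$$D=D|_{\kappa=\bar\kappa}+z\cdot e+\tfrac12z^2\partial_v.$$
Since $Dw_1$ has no poles in $\kappa$, the polynomial $z^2$ divides $D(z^2)$. Hence the symmetric part of $e_i\bar\kappa_j$ is a multiple of $\delta_{ij}$. The integrable distribution $n^\perp$ contains the $e_i$ but not $\partial_v$, and $[e_i,e_j]=(e_i\bar\kappa_j-e_j\bar\kappa_i)\partial_v$. It follows that
$$e_i\bar\kappa_j=\rho\,\delta_{ij}\qquad\hbox{for some }\rho\in\Omega.\tag{6.5}$$

Give a term $bh^j$, with $b\in\Omega(z)$, the *weight* $\nu(b)+2j$. In (2.7), $\partial_q$ raises weights by at least 1, and $\partial_\omega-\bar\kappa\cdot\partial_q$ raises them by at least 2. A spacetime derivative $\partial$ lowers them by at most 1, its leading part being $-(\partial\bar\kappa)\cdot\partial_z$.

Therefore $\circ$ does not lower total weight. By (6.5), the product it induces on the parts of lowest weight is
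$$a*b=\exp(h\rho\,\partial_z\cdot\partial_{z'})\,a(z)b(z')\big|_{z'=z}=T^{-1}(Ta\cdot Tb),\qquad T=\exp(-\tfrac12h\rho\Delta_z).\tag{6.6}$$

Let $d_j$ be the weight of $g_jh^j$, with $d_0=0$. The operator $\cal G$ does not lower weights, and all terms of $\iota_2\Psi-1$ have weight at least 2. For $j\ge p$ and $0\le i\le j$, the coefficient of $h^j\tau^{-i}$ in (6.2) therefore shows that
$$h^j\Delta_z^ig_{j-i}\quad\hbox{has weight at least}\quad2+\min_{l<j}d_l .\tag{6.7}$$

The case $i=0$ shows that the minimum of the $d_j$ exists and is attained only for $j<p$. So the lowest weight part $\hat g$ of $g$ is a polynomial in $h$. The other cases give $\Delta_z^i\hat g_j=0$ for $i+j\ge p$, so $T\hat g$ is also a nonzero polynomial in $h$.

The same is true for the lowest weight part $\hat g'$ of $g^{-1}$. By (6.6), $\hat g*\hat g'$ is nonzero, so it is the lowest weight part of $g\circ g^{-1}=1$. Thus $T\hat g\cdot T\hat g'=1$. Both polynomials must be independent of $h$, whence $\hat g=1$. In particular $d_1>0$, which is the second bound.

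This contradiction shows that $f=0$. Hence $u$ is algebraic, and so are all the $w_j$.

### 6.4. The potential is rational

The next lemma holds for all $p\ge1$.

**Lemma 5.** *If $u$ is algebraic, so are the $a_i$ and $b_i$. At a generic point of a hypersurface $\xi=0$, every branch of $u$ is $O(\xi^{-2})$. If the hypersurface is characteristic, every branch is $O(\xi^{-1})$.*

*Proof.* By (2.8) the $B_j$ are algebraic. By (2.5), so are the restrictions to $\Gamma=0$ of all derivatives of $V$. For fixed $x'$, each $a_i$ is a linear combination of the functions $\partial_{x'}^JV(\cdot,x')$. It is therefore algebraic on null lines, and hence algebraic. The same argument applies to the $b_i$.

It follows that $L\phi=0$ has a nonzero algebraic solution. If $V\ne0$, take $a_1$. If $V=0$, take $\tau^{-p}B_j$ for the last nonzero $B_j$, and use (2.6). Substituting the Puiseux expansion of $\phi$ in $u=\Box\phi/\phi$ gives both estimates, because $(\partial\xi)^2=O(\xi)$ in the characteristic case. ∎

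After an inversion about a generic point, every branch of $u$ is $O(t^{-2})$ at infinity on a generic null line with affine parameter $t$. We assume this from now on, and choose $W$ accordingly.

Suppose that $\iota_1u\ne\iota_2u$ for some $\varepsilon$. On a generic null line, $f$ is then a nonconstant algebraic function of $t$, so it has a pole. The pole cannot lie over $t=\infty$. Hence, along some hypersurface $\xi=0$, a branch of $\iota_2u-\iota_1u$ has leading term $\chi\,\xi^{-b}$ with $b>1$. By Lemma 5 this hypersurface is not characteristic.

The leading coefficient of $f$ along it is a nonzero multiple of $\chi/(k\cdot\partial\xi)$. Since $\partial\xi$ is not null, $\Delta_\kappa^{p-1}$ does not annihilate this function. This contradicts (6.3), and completes the proof of Proposition 2.

## 7. Equivalence between finite rank and LC

### 7.1. Necessity

We first locate the poles, by a conformal version of the zero residue argument of Berest and Veselov [16]. Since $w_1$ is rational, $u\,dt$ has no residues on generic null lines. This excludes simple poles. By Lemma 5, every pole is therefore double and non-characteristic.

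Near a generic point of a pole, write $u=\xi^{-2}$. The residue on a line is $-\xi''/\xi'^3$, so $k^ak^b\partial_a\partial_b\xi=0$ on $\xi=0$ for all null $k$. The Hessian of $\xi$ is thus proportional to the metric there. The hypersurface is totally umbilic, and is therefore a sphere or hyperplane $(\alpha,X)=0$, with $(\alpha,\alpha)\ne0$.

Write $\xi=(\alpha,X)\chi$. Since $(\alpha,X)$ is affine on null lines, the same condition gives $d\chi=0$ on the hypersurface. Hence $u-c_\alpha/(\alpha,X)^2$ is regular along it, for some constant $c_\alpha\ne0$. Subtracting all these terms leaves a polynomial which decays along generic null lines, and so vanishes. Thus $u$ has the form (3.2), with the $c_\alpha$ still to be determined.

To obtain the locus conditions we adapt an argument of Duistermaat and Grünbaum [17], also used in [9]. Fix $\alpha$, normalised by $(\alpha,\alpha)=1$, and make a conformal transformation so that $(\alpha,X)$ is a Cartesian coordinate $x_1$. Then
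$$u=c_\alpha x_1^{-2}+\sum_{i\ge0}u_ix_1^i .$$

For generic $x'$, consider the formal solution $e^{\omega\vartheta}\tau^{-p}\sum B_jh^j$. Its coefficients are rational. Their pole orders along $x_1=0$ are bounded, by (2.5) and Lemma 5. Let $\mu$ be the largest of these orders. We have $\mu\ge1$, because $B_1$ has a pole.

The solution can thus be written as $e^{\omega\vartheta_0}\sum_{j\ge0}\phi_jx_1^{j-\mu}$. Here $\vartheta_0=\vartheta|_{x_1=0}$, the $\phi_j$ are Laurent series in $h$, and $\phi_0\ne0$. The lowest term of the wave equation gives $c_\alpha=\mu(\mu+1)$, and the others give
$$j(j-2\mu-1)\,\phi_j={\cal P}\phi_{j-2}+\sum_{i\ge0}u_i\,\phi_{j-2-i}.\tag{7.1}$$
The operator $\cal P$ is minus the tangential part of $\Box$, conjugated by $e^{\omega\vartheta_0}$. Its leading term in $\omega$ is multiplication by $\Lambda=\omega^2(\partial_1\vartheta)^2|_{x_1=0}\ne0$.

Suppose that the first nonzero odd coefficient of $u$ is $u_{2l-1}$, with $l\le\mu$. The factor $j(j-2\mu-1)$ is negative for $0<j\le2\mu$. So the odd $\phi_j$ vanish for $j<2l+1$. For $i\le\mu$, the leading term of $\phi_{2i}$ is a positive multiple of that of $(-\Lambda)^i\phi_0$.

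By induction on $i\le\mu-l$, the right hand side of (7.1) for $j=2l+1+2i$ has, as leading term, a positive multiple of that of $(-\Lambda)^iu_{2l-1}\phi_0$. For $i=\mu-l$ the left hand side is zero, a contradiction. Hence
$$u_1=u_3=\cdots=u_{2\mu-1}=0.\tag{7.2}$$

It remains to pass from the null cone to all of ${\bf C}^{m+2}$. The projection $\tilde X$ of $X(x)$ on $\alpha^\perp$ is even in $x_1$, and the odd part of $u$ is
$$-\sum_{l\ge1}2l\,x_1^{2l-1}R_{\alpha,l}(\tilde X).$$
Suppose that $l\le\mu$, and that $R_{\alpha,1},\ldots,R_{\alpha,l-1}$ vanish on $\alpha^\perp$. By (7.2), $R_{\alpha,l}$ vanishes on the null cone of $\alpha^\perp$.

Group its terms according to the plane spanned by $\alpha$ and $\beta$. On $\alpha^\perp$, each group is a constant divided by a power of one linear form. Different groups have different polar divisors on the cone, so each constant is zero. This proves (3.3).

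The same grouping shows that the vectors of a locus configuration lying in a linear subspace again form a locus configuration.

### 7.2. Sufficiency

Let $\cal A$ be a locus configuration, and let $Y=X(x')$. By (3.4), the finite sum $\sum\psi_j(X,Y)F_j((X,Y))$ is annihilated by $\Delta_X-u_{\cal A}$. It is homogeneous of degree $-p$ in $X$. In this degree, restriction to $X=X(x)$ turns $\Delta_X$ into $\Box$ [18].

We therefore obtain a solution of the form (2.1) with $A_j=2^j\psi_j$. By Lemma 1,
$$V(x,x')=2^p\sum_{j\ge p}\psi_j\bigl(X(x),X(x')\bigr)\,{(-\Gamma/2)^{j-p}\over(j-p)!}.\tag{7.3}$$
This is a polynomial in $(x,x')$ divided by a function of $x$ times a function of $x'$. It has finite rank, which proves (b).

If a smooth $u$ satisfies R$_r$, we now know that $V$ is analytic on ${\cal M}\times{\cal M}$, and hence is a sum of at most $r$ products. Then (3.1) gives TF$_r$ and CPP$_r$, and for $r=0$ we have $V=0$. With section 4, this proves (a).

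## 8. Equivalence between HP and LC$_{p-1}$

By (7.3), LC$_{p-1}$ implies HP. Conversely, HP implies that $u=u_{\cal A}$, and that $\psi_p$ vanishes on *null pairs*, those with $(X,X)=(Y,Y)=(X,Y)=0$.

We shall use a simple uniqueness principle. Let a rational function of $X$ be homogeneous of negative degree, with poles only on the hyperplanes of $\cal A$. If $Y\cdot\partial_X$ annihilates it for a generic $Y$, it is zero, because it is constant on lines along which it decays.

Applied to (3.4), this principle has three consequences:

- $\psi_j$ depends only on the products $(\alpha,X)$ and $(\alpha,Y)$.
- If $\psi_p$ vanishes identically, so do all later $\psi_j$.
- $\psi_1=-\frac12\sum_\alpha c_\alpha/[(\alpha,X)(\alpha,Y)]$.

Given a vector $e$, let ${\cal A}'={\cal A}\cap e^\perp$, with functions $\psi'_j$. We claim that, as $t\to\infty$,
$$\psi_j(X+te,Y)=\psi'_j(X,Y)+{\gamma(Y)\over t}\,\psi'_{j-1}(X,Y)+O(t^{-2}),\qquad\gamma(Y)=-{1\over2}\sum_{\alpha\notin{\cal A}'}{c_\alpha\over(\alpha,e)(\alpha,Y)}.\tag{8.1}$$
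For $j=1$ this is explicit. In general, the coefficient of $t^{-i}$ on the left has degree $i-j$ in $X$. Since $u_{\cal A}(X+te)=u_{{\cal A}'}(X)+O(t^{-2})$, the coefficients with $i\le1$ obey, inductively, the recursion (3.4) for ${\cal A}'$. The uniqueness principle then gives (8.1) by induction on $j$. Note that $\gamma\ne0$ if ${\cal A}'\ne\cal A$.

Suppose that $\cal A$ contains $p$ independent vectors $\alpha_1,\ldots,\alpha_p$. Let ${\cal A}_i$ be the part of $\cal A$ in the span of the first $i$ of them, with functions $\psi^{(i)}_j$. Applying (8.1) to ${\cal A}_{i-1}\subset{\cal A}_i$ shows, by induction, that
$$\psi^{(i)}_i\ne0,\qquad i=0,\ldots,p.\tag{8.2}$$

The space ${\cal A}_p^\perp$ has dimension $p+4$, and the quadratic form has rank at least 4 on it. A generic null vector $e$ in this space satisfies ${\cal A}\cap e^\perp={\cal A}_p$. It also lies in a nondegenerate four-dimensional subspace $Z\subset{\cal A}_p^\perp$, and $Z\cap e^\perp$ contains a nondegenerate plane. Every complex symmetric $2\times2$ matrix is the Gram matrix of two vectors in that plane.

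By changing only the $Z$-components of a generic pair $(X,Y)$, we can therefore make it a null pair orthogonal to $e$. Adding a multiple of $e$ to $Y$, we also keep $Y$ off the hyperplanes of $\cal A$. These changes do not affect $\psi_p^{(p)}(X,Y)$.

Now $(X+te,Y)$ is a null pair for every $t$, so (8.1) gives $\psi^{(p)}_p(X,Y)=0$. This contradicts (8.2).

Hence $\cal A$ spans a space of dimension at most $p-1$. The same change of $Z$-components, now with $Z\subset{\cal A}^\perp$, shows that $\psi_p$ vanishes identically. This is LC$_{p-1}$.

Finally, an element of $O(m+2,{\bf C})$ takes a nondegenerate plane in ${\cal A}^\perp$ to the plane of the coordinates $X_\pm$. Each $(\alpha,X(x))$ then becomes a linear form in $x$, and $u$ becomes homogeneous of degree $-2$. The theorem is proved.

## 9. Conclusions and open questions

For equation (1.2), the equivalence of HP, TF and CPP found in [1] is the rank zero case of an equivalence valid for every rank. As in two dimensions, it leads to an exactly solvable class of equations.

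The connection between HP and progressing waves suggested in section 8 of [1] can be read off from Lemma 1. When HP holds,
$$\phi=\tau^{-p}\sum_{j<p}B_j\,R^{(p-1-j)}(\vartheta)$$
is an exact solution for every wave form $R$, of order at most $(m-4)/2$.

The theorem also settles the conjecture of [9].

**Corollary.** *Let $u$ be analytic in any number of variables, and suppose that the sequence of Hadamard coefficients of $\Box-u$ terminates. Then*
$$u=\sum_i{\mu_i(\mu_i+1)\,a_i^2\over(a_i\cdot x+b_i)^2},$$
*where the non-null hyperplanes $a_i\cdot x+b_i=0$, with multiplicities $\mu_i$, form an affine locus configuration in the sense of [9].*

*Proof.* Adding variables on which $u$ does not depend leaves the $U_j$ unchanged. Add at least one, and enough for $m$ to be even and $V$ to vanish. By the theorem, $u=u_{\cal A}(X(x))$. Its poles are invariant under translation in the new variables, so they are hyperplanes. Setting $X=X(x)$ in (3.3) gives the affine locus equations. ∎

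In low dimensions, part (c) is completely explicit. For $m=4$ it gives $u=0$. For $m=6$ it allows in addition only $u=2(\alpha,\alpha)/(\alpha,X)^2$, the complex conformal images of Stellmacher's example. For $m=8$ the configuration lies in a plane, where the locus configurations are known [5,7,9].

The following problems remain open.

(i) Which are all the locus configurations? The theorem reduces Hadamard's problem for (1.2) to the algebraic equations (3.3), but does not solve them. A list of known solutions is given in [19].

(ii) What happens when $H_a$ is not closed? The leading amplitude of a plane wave is then nontrivial, and the argument of section 5 does not apply to it.

(iii) What happens when the metric is not conformally flat? Plane wave spacetimes give Huygens equations containing arbitrary functions [10], and further examples exist [20], so the answer must take a different form.

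## References

[1] Bombelli L and Sonego S 1994 Relationships between various characterisations of wave tails *J. Phys. A: Math. Gen.* **27** 7177 (arXiv:math-ph/0002026)

[2] Hadamard J 1923 *Lectures on Cauchy's Problem in Linear Partial Differential Equations* (New Haven: Yale University Press)

[3] Mathisson M 1939 Le problème de M. Hadamard relatif à la diffusion des ondes *Acta Math.* **71** 249–82

[4] Stellmacher K L 1955 Eine Klasse huyghenscher Differentialgleichungen und ihre Integration *Math. Ann.* **130** 219–33

[5] Lagnese J E and Stellmacher K L 1967 A method of generating classes of Huygens' operators *J. Math. Mech.* **17** 461–72; Lagnese J E 1968 A solution of Hadamard's problem for a restricted class of operators *Proc. Amer. Math. Soc.* **19** 981–8

[6] Iliev P 2005 Finite heat kernel expansions on the real line (arXiv:math-ph/0504046)

[7] Berest Yu Yu and Loutsenko I M 1997 Huygens' principle in Minkowski spaces and soliton solutions of the Korteweg–de Vries equation (arXiv:solv-int/9704012); Berest Yu Yu 1997 Solution of a restricted Hadamard problem on Minkowski spaces *Commun. Pure Appl. Math.* **50** 1019–52

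[8] Berest Yu Yu and Veselov A P 1994 Huygens' principle and integrability *Russ. Math. Surv.* **49** (6) 5–77

[9] Chalykh O A, Feigin M V and Veselov A P 1999 Multidimensional Baker–Akhiezer functions and Huygens' principle *Commun. Math. Phys.* **206** 533–66 (arXiv:math-ph/9903019)

[10] Friedlander F G 1975 *The Wave Equation on a Curved Space-time* (Cambridge: Cambridge University Press); Günther P 1988 *Huygens' Principle and Hyperbolic Equations* (Boston: Academic)

[11] Yagdjian K 2012 Huygens' principle for the Klein–Gordon equation in the de Sitter spacetime (arXiv:1206.0239)

[12] Pavlov D, Pogudin G and Razmyslov Yu P 2021 From algebra to analysis: new proofs of theorems by Ritt and Seidenberg (arXiv:2107.03012), theorem 1

[13] Magid A R 1994 *Lectures on Differential Galois Theory* (Providence: American Mathematical Society)

[14] Bochner S and Martin W T 1948 *Several Complex Variables* (Princeton: Princeton University Press) ch IX

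[15] Baouendi M S, Ebenfelt P and Rothschild L P 1996 Algebraicity of holomorphic mappings between real algebraic sets in ${\bf C}^n$ *Acta Math.* **177** 225–73

[16] Berest Yu Yu and Veselov A P 2000 On the structure of singularities of integrable Schrödinger operators *Lett. Math. Phys.* **52** 103–11

[17] Duistermaat J J and Grünbaum F A 1986 Differential equations in the spectral parameter *Commun. Math. Phys.* **103** 177–240

[18] Dirac P A M 1936 Wave equations in conformal space *Ann. Math.* **37** 429–42

[19] Berest Yu and Chalykh O 2020 Deformed Calogero–Moser operators and ideals of rational Cherednik algebras (arXiv:2002.08691)

[20] Czapor S R and McLenaghan R G 2016 An example of a non-trivial, non-self-adjoint Huygens differential equation in four independent variables *Z. Anal. Anwend.* **35** 199–210
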